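# Deterministic truthful auctions with polylogarithmic approximation outside a narrow window

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic truthful auction for subadditive bidders that uses polynomial communication. It approximates the optimal welfare within a polylogarithmic factor on every input, except when one explicit statistic of the input falls in an interval of length three. In large markets its ratio is $O(\log m)$ for submodular and XOS bidders, where $m$ is the number of items. The best published deterministic ratio is about $\sqrt m$.

## 1 Introduction

This work shows that deterministic truthful auctions can be exponentially better than the known ones on all inputs outside a narrow window.

Nisan and Ronen [20] asked how much an algorithm loses by having to be truthful. For scheduling unrelated machines, Christodoulou, Koutsoupias and Kovács [9] proved that no deterministic truthful mechanism beats VCG. The other central instance of the question is the combinatorial auction, in which $m$ items are divided among $n$ bidders so as to maximize their total value. Here VCG is optimal but needs exponential communication, so the question concerns mechanisms that communicate polynomially many bits.

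For subadditive bidders, algorithms achieve ratio $2$ [14], and randomized truthful mechanisms achieve $(\log\log m)^{O(1)}$ [4]. Deterministic truthful mechanisms are far behind. The ratio $O(\sqrt m)$ of Dobzinski, Nisan and Schapira [11] has been improved only to $O(\sqrt{m/\log m})$, by Qiu and Weinberg [23]. Both mechanisms run VCG on a restricted set of allocations, and no such *maximal-in-range* mechanism can beat $\Omega(\sqrt m/\log m)$, even for submodular bidders [23]. It has been conjectured that, as in scheduling, no deterministic mechanism does better than these VCG-based ones (see [23, 24]).

Let $\mathrm{LP}$ be the optimal fractional welfare, and let $V$ be the largest value that a single bidder has for all the items. We call
$$\sigma=\mathrm{LP}/V\in[1,m]$$
the *size of the market*.

**Theorem 1.** *There is $\Gamma_0=\log^{O(1)}(nm)$ such that, for every $\Gamma\ge\Gamma_0$, some deterministic truthful mechanism for subadditive bidders uses polynomial communication and has the following guarantees.*

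*(a) If $\sigma>\Gamma+1$, its approximation ratio is $O(\log^2 m)$. It is $O(\log m)$ if the valuations are XOS, and in particular if they are submodular.*

*(b) If $\sigma\le\Gamma-2$, its approximation ratio is at most $\Gamma^2$.*

Part (a) applies whenever each bidder's value for all the items is less than a $1/(\Gamma+1)$ fraction of the optimal welfare. We know of no published deterministic mechanism that improves polynomially on $\sqrt m$ even under this assumption.

The theorem falls short of a worst-case guarantee. When $\Gamma-2<\sigma\le\Gamma+1$, the mechanism is still truthful and feasible, but we prove no bound on its welfare. The designer chooses where this window lies, however, and disjoint windows give the following.

**Corollary 2.** *For every $k\ge2$ there are $k$ deterministic truthful mechanisms with polynomial communication such that, on every subadditive input, all but at most one of them have ratio at most $(\Gamma_0+3k)^2$.*

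In particular, a single random bit suffices for a universally truthful polylogarithmic approximation on all inputs. Our results concern communication only, and we have not optimized the constants or the exponent of $\Gamma_0$, which are large.

### 1.1 Further related work

Known lower bounds for arbitrary deterministic truthful auctions in the communication model separate them from algorithms only by constant factors [3, 24]. Stronger bounds hold for implementation in dominant strategies [13]; see also the recent work of Qiu [22].

Our mechanism sells items at posted prices, as do the randomized mechanisms of [12, 10, 18]. We analyze it by the usual split of welfare into revenue and utility [15].

The idea of replacing random bits by the reports of other bidders, through a hat-guessing strategy, is due to Aggarwal et al. [1], who used it for digital goods. Our setting has the additional difficulty that bidders compete for the same items. Our rule for dividing items among three groups, in which each share is determined by the other two groups, is inspired by the three-party processes without causal order of Baumeler and Wolf [5]. Our use of estimates that a single bidder can hardly move is in the spirit of Goldberg and Hartline [16].

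We also need digraphs without short cycles in which every small set of vertices is dominated. Their existence was proved by Anbalagan et al. [2]. We give a direct construction because we need a bound on the size.

## 2 Preliminaries

There is a set $N=[n]$ of bidders and a set $M$ of $m\ge2$ items. By adding bidders with zero values, we assume that $n\ge 2$ is a power of two.

Bidder $i$ has a monotone valuation $v_i:2^M\to\mathbb Z_{\ge0}$ with $v_i(\emptyset)=0$. It is *subadditive*, meaning that $v_i(S\cup T)\le v_i(S)+v_i(T)$. A valuation is *XOS* if it is a maximum of nonnegative additive functions. We write $V_i=v_i(M)$ and $V=\max_iV_i$, and we assume $V>0$ when discussing ratios. The *welfare* of an allocation is the sum of the bidders' values, and $\mathrm{OPT}$ is its maximum.

### 2.1 Mechanism design setting

A deterministic mechanism maps the reported valuations to disjoint bundles and to payments. The utility of a bidder is his value minus his payment. The mechanism is *truthful* if, for all valuations of the others, every bidder maximizes his utility by reporting his own valuation. This is the standard ex-post notion [23, 24].

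The outcome is computed by a blackboard protocol in which each bidder knows only his own valuation. *Polynomial communication* means polynomial in $n$, $m$ and the number of bits of a value.

### 2.2 Fractional welfare and certificates

For $I\subseteq N$, let $\mathrm{LP}(I)$ be the maximum of $\sum_{i\in I}\sum_S z_{i,S}\,v_i(S)$ over all $z\ge0$ in which every bidder and every item has total weight at most $1$. Let $\mathrm{LP}=\mathrm{LP}(N)$.

The function $\mathrm{LP}(\cdot)$ is monotone and subadditive, $\mathrm{LP}(\{i\})=V_i$, and $\mathrm{OPT}\le\mathrm{LP}$. Each $\mathrm{LP}(I)$ can be computed exactly with polynomial communication, using demand queries [21, 7].

For a vector $q$ indexed by items, we write $q(S)=\sum_{x\in S}q_x$. A *clause* of $v_i$ is a vector $q\ge0$ with $q(T)\le v_i(T)$ for all $T$. We use the following known fact [10, 6]: there is $\beta=O(\log m)$ such that, for every subadditive $v_i$ and every $S$, some clause has $q(S)\ge v_i(S)/\beta$. For XOS valuations this holds with $1$ in place of $\beta$.

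A *certificate* consists of a set of items, each with an owner $o(x)\in N$ and a weight $q_x>0$. All other items have weight $0$. The certificate is *valid* if $q(T)\le v_i(T)$ whenever $i$ owns all items of $T$. It is *$K$-spread* if it is nonempty and no bidder owns more than $q(M)/K$ of the weight.

The next lemma is the greedy algorithm of [11].

**Lemma 3.** *The bidders in $I$ can compute, with polynomial communication, a valid certificate with owners in $I$ such that $q(M)\ge \mathrm{LP}(I)/(4\beta)$ and every positive weight is at least $\mathrm{LP}(I)/(4\beta m)$. For XOS valuations, $q(M)\ge\mathrm{LP}(I)/4$.*

*Proof.* Start with $q=0$ and process the bidders of $I$ in order. Bidder $i$ chooses a clause $a$ that maximizes $u_i=\sum_x\max(a_x-q_x,0)$. He becomes the owner of each item with $a_x>q_x$ and raises its weight to $a_x$. He can choose $a$ to be a vertex of the polytope of clauses, so it has polynomially many bits.

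The resulting certificate is valid, and $\sum_iu_i=q(M)$. Weights only increase, so the final weights satisfy $v_i(S)/\beta\le u_i+q(S)$ for all $i$ and $S$. Summing against an optimal fractional solution gives $\mathrm{LP}(I)/\beta\le2q(M)$. The same holds without $\beta$ for XOS valuations.

Finally, discard the items of weight less than $q(M)/(2m)$. This loses at most half of the weight. ∎

We fix all tie-breaking, so the certificate of $I$ depends only on the valuations in $I$.

## 3 The main argument

Suppose that we could give every item a random power of two as its price, from a range of $O(\log m)$ values. Then an $\Omega(1/\log m)$ fraction of a certificate's weight would be priced correctly, and selling at these prices would give the desired ratio. A deterministic mechanism must obtain this randomness from the reports, without letting a bidder influence his own prices.

We divide the bidders into three classes of comparable value. Each class casts a *vote*, which selects a pseudo-random coloring of the items and the bidders. A class is offered the items that both other classes give its color. The three offers are disjoint, because any two classes are judged by the third.

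Two difficulties remain:

1. The classes depend on the reports, so different bidders may have slightly different views of them.
2. The valuations may be chosen to defeat the particular colorings that the votes select.

The next two theorems address these difficulties. Throughout, we use the parameters
$$g=108,\qquad C=g\,2^{g},\qquad L=\lceil\log_2(224\beta m)\rceil,\qquad \delta=C^{-2g}/L .$$

A *staircase* is a nondecreasing function $G:\{0,\dots,n\}\to[0,\Gamma]$ with $G(0)=0$, $G(n)=\Gamma$ and increments at most $1$. It will describe how value accumulates along the list of bidders.

**Theorem 4 (Teams).** *Let $\Gamma\ge28(20\log_2n+28)$. There is a finite set of objects, called teams, each with a class in $\{1,2,3\}$, a type in $[g]$, and an interval $(c,c']$ of bidders. Every staircase $G$ gives every team $A$ a score $s_G(A)$, with the following properties.*

1. *$|s_G(A)-s_{G'}(A)|\le\|G-G'\|_\infty$.*
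2. *Every class contains a team of score at least $0$.*
3. *The teams of score at least $-8$ have distinct types, and each satisfies $G(c')-G(c)\ge\Gamma/14$. Two such teams from different classes have no bidder in common.*

For the second theorem, consider a finite ordered set $\mathcal Y$ of *votes*. Each vote $y$ comes with two functions
$$\mathrm{col}_y:N\sqcup M\to[C],\qquad \mathrm{lev}_y:M\to\mathbb Z_L .$$

A *test* is a pair $(\Theta,\chi)$ with $\Theta\subseteq\mathcal Y$, $1\le|\Theta|\le g$ and $\chi\in[C]$. It *matches* a triple $(i,x,\lambda)\in N\times M\times\mathbb Z_L$ if
$$\mathrm{col}_y(i)=\mathrm{col}_y(x)=\chi\ \text{ for all }y\in\Theta,\qquad\text{and}\qquad \mathrm{lev}_{\min\Theta}(x)=\lambda .$$

For an item $x$ of a certificate, let $\pi_x$ be the power of two in $(q_x/4,\,q_x/2]$. The test matches $x$ if it matches the triple $(o(x),\,x,\,\log_2\pi_x \bmod L)$. The test is *good* for the certificate if the matched items have weight at least $\delta q(M)/4$, and it is *bad* otherwise.

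**Theorem 5 (Votes).** *There are $K=\log^{O(1)}(nm)$ with $K\ge16/\delta$, a set of votes as above, and a rule by which every certificate casts a vote, with the following property. In every nonempty collection of at most $g$ certificates, all $K$-spread, there is one for which every test formed from votes cast by the collection is good.*

The two theorems are proved in Sections 4 and 5. We set
$$\Gamma_0=\max\{56\beta K,\ 28(20\log_2n+28)\}$$
and fix $\Gamma\ge\Gamma_0$. We identify a team with its bidders when convenient. The *vote of a team* is the vote cast by its certificate from Lemma 3.

### 3.1 Markets

A *panel* is a set of teams. It is *admissible* for a staircase $G$ if it contains every team of score at least $0$ and only teams of score at least $-8$. By Theorem 4, an admissible panel has at most $g$ teams and includes teams of all three classes.

**Definition 6 (Market).** A market is a pair $(\mathcal P,A)$, where $\mathcal P$ is an admissible panel for some staircase and $A\in\mathcal P$.

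- Its *judges* are the teams of $\mathcal P$ whose class differs from that of $A$. Let $\Theta$ be the set of their votes, and let $\Lambda$ be the LP value of their bidders.
- Its *color* $\chi\in[C]$ encodes the type of $A$ together with the set of types in $\mathcal P$.
- Its *members* are the bidders of $A$ that have color $\chi$ under every vote in $\Theta$.
- Its *items* are those that have color $\chi$ under every vote in $\Theta$. If $\Lambda=0$, it has no items.
- The *price* of an item $x$ is the unique power of two in $(2^{-L}\Lambda,\Lambda]$ whose exponent is $\mathrm{lev}_{\min\Theta}(x)$ modulo $L$.

The members are considered in order of index. Each in turn selects a utility-maximizing set among the items not yet selected, with a fixed tie-breaking rule. This set is his *pick*.

The judges are disjoint from $A$. Hence the members, items and prices of the market do not depend on any report from $A$.

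**Lemma 7.** *Two distinct markets whose panels are admissible for the same staircase have no common item and no common member.*

*Proof.* Call the markets $(\mathcal P,A)$ and $(\mathcal P',A')$. All teams in the two panels have score at least $-8$, so they are determined by their types. The markets therefore have different colors.

Choose a class that contains neither $A$ nor $A'$. It has a team of score at least $0$. This team belongs to both panels, so it is a judge of both markets. Its vote gives each item and each bidder only one color. ∎

### 3.2 The mechanism

Whenever the denominators are positive, define
$$G(t)=\Gamma\,\frac{\mathrm{LP}([t])}{\mathrm{LP}(N)},\qquad G_i(t)=\Gamma\,\frac{\mathrm{LP}([t]\setminus\{i\})}{\mathrm{LP}(N\setminus\{i\})}.$$

Bidder $i$ is *admitted* if $V_j<\mathrm{LP}(N\setminus\{i\})/\Gamma$ for all $j\ne i$. In this case $G_i$ is a staircase, by subadditivity of $\mathrm{LP}(\cdot)$.

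A panel is *open for $i$* if it contains every team of $G_i$-score at least $-2$ and only teams of $G_i$-score at least $-6$. Such panels are admissible for $G_i$. By Lemma 7, bidder $i$ is a member of at most one market whose panel is open for him.

The mechanism has two steps.

1. If $i$ is admitted and is a member of a market whose panel is open for him, let $S_i$ be his pick in that market and let $p_i$ be its total price. Otherwise let $S_i=\emptyset$ and $p_i=0$.

2. For each $i$, define
$$P_i=\max\Bigl\{\max_{j\ne i}V_j,\ \frac{\mathrm{LP}(N\setminus\{i\})}{\Gamma-1}\Bigr\}.$$
Let $\ell$ be the first bidder with $V_\ell=V$. If $V_\ell-P_\ell\ge v_\ell(S_\ell)-p_\ell$, then $\ell$ receives $M$ and pays $P_\ell$. All other bidders, and also $\ell$ if this inequality fails, receive $S_i$ and pay $p_i$.

The mechanism computes polynomially many LP values. For each bidder it examines a constant number of panels, each of which needs a constant number of certificates and at most $gn$ picks. Votes and colorings are fixed functions of the certificates. Hence the communication is polynomial.

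**Lemma 8.** *The mechanism is truthful.*

*Proof.* Fix the reports of all bidders other than $i$. They determine whether $i$ is admitted and which panels are open for him. They also determine whether he belongs to a market of such a panel, the prices there, and the picks of the earlier members. Finally, they determine $P_i$.

So every report gives $i$ either a subset of a fixed set of items at fixed item prices, or $M$ at price $P_i$. Under a truthful report, $S_i$ is a best option of the first kind, and it has nonnegative utility.

If $i\ne\ell$, then $V_i\le P_i$, so the second option is no better. If $i=\ell$, he receives the better of the two options. ∎

**Lemma 9.** *If $V<\mathrm{LP}/\Gamma$, then $G$ is a staircase and $\|G-G_i\|_\infty\le2$ for every $i$.*

*Proof.* The increments of $G$ are at most $\Gamma V/\mathrm{LP}<1$.

Let $a=\mathrm{LP}([t])$ and $b=\mathrm{LP}$. Removing bidder $i$ decreases these numbers by some $a',b'\in[0,V_i]$. Since $a\le b$,
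$$\Bigl|\frac{a-a'}{b-b'}-\frac ab\Bigr|=\frac{|ab'-a'b|}{b(b-b')}\le\frac{V_i}{b-V_i}\le\frac1{\Gamma-1}.$$
Multiplying by $\Gamma$ gives the claim. ∎

**Lemma 10.** *The allocated bundles are disjoint.*

*Proof.* Suppose first that $\ell$ receives $M$ in step 2. Then $V_\ell\ge P_\ell$, so
$$\mathrm{LP}\le\mathrm{LP}(N\setminus\{\ell\})+V_\ell\le\Gamma V_\ell. \tag{1}$$
Hence no other bidder is admitted, and the others receive nothing.

Otherwise every bidder receives $S_i$. We may assume that at least two bidders are admitted. Each bidder is then constrained by the admission of another one, so $V<\mathrm{LP}/\Gamma$.

By Lemma 9 and property 1 of Theorem 4, every panel that is open for an admitted bidder is admissible for the common staircase $G$. Picks in different markets are therefore disjoint by Lemma 7. Picks in the same market are disjoint by construction. ∎

### 3.3 The welfare

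*Proof of Theorem 1.* It remains to prove the two guarantees.

**(a)** Suppose $\sigma>\Gamma+1$. Then $\mathrm{LP}(N\setminus\{i\})\ge\mathrm{LP}-V>\Gamma V$, so every bidder is admitted. Inequality (1) is false, so every bidder receives $S_i$.

Let $\mathcal P$ be the set of teams of $G$-score at least $-4$. By Lemma 9, this panel is open for every bidder. Each team $A=(c,c']$ in it satisfies
$$\mathrm{LP}(A)\ge\mathrm{LP}([c'])-\mathrm{LP}([c])\ge\mathrm{LP}/14 .$$
By Lemma 3, its certificate has
$$q(M)\ge\frac{\mathrm{LP}}{56\beta},\qquad q_x\ge\frac{\mathrm{LP}}{56\beta m}\ \text{ for each of its items}. \tag{2}$$
No bidder owns more than $V<\mathrm{LP}/(56\beta K)$ of the weight, so the certificate is $K$-spread.

Apply Theorem 5 to the certificates of the teams in $\mathcal P$. It gives a team $A$, with certificate $q$, for which the test $(\Theta,\chi)$ of the market $(\mathcal P,A)$ is good. Let $X$ be the set of matched items, so that $q(X)\ge\delta q(M)/4$.

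Every $x\in X$ is an item of this market, and its owner is a member. Moreover, its price is exactly $\pi_x$. To see this, note that $\mathrm{LP}/14\le\Lambda\le\mathrm{LP}$. Together with (2) and $q_x\le V$, this gives
$$2^{-L}\Lambda\le\frac{\mathrm{LP}}{224\beta m}<\pi_x\le\Lambda .$$
The exponent of $\pi_x$ has the required residue because $x$ is matched.

All members of the market receive their picks. Let $Z$ be the union of these picks. The members pay at least
$$\pi(X\cap Z)\ge q(X\cap Z)/4 .$$
Each member could have picked the items of $X\setminus Z$ that he owns. By validity of the certificate, the utilities of the members therefore sum to at least
$$q(X\setminus Z)-\pi(X\setminus Z)\ge q(X\setminus Z)/2 .$$
Adding payments and utilities, the welfare is at least
$$\frac{q(X)}4\ge\frac{\delta\,q(M)}{16}\ge\frac{\delta\,\mathrm{LP}}{896\beta}.$$

Since $1/\delta=O(\log m)$, the ratio is $O(\log^2m)$. For XOS valuations, Lemma 3 gives $q(M)\ge\mathrm{LP}/56$, and the ratio is $O(\log m)$.

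**(b)** Suppose $\sigma\le\Gamma-2$. Then $P_\ell\le V$. If $\ell$ is not admitted, he receives $M$, and the welfare is $V\ge\mathrm{LP}/\Gamma$.

If $\ell$ is admitted, then $P_\ell\le\mathrm{LP}/(\Gamma-1)$. His utility, and hence the welfare, is at least
$$V-P_\ell\ge\frac{\mathrm{LP}}{\Gamma-2}-\frac{\mathrm{LP}}{\Gamma-1}\ge\frac{\mathrm{LP}}{\Gamma^2}.\qquad∎$$

*Proof of Corollary 2.* Take $\Gamma=\Gamma_0+3j$ for $j=0,\dots,k-1$. The windows $(\Gamma-2,\Gamma+1]$ are disjoint. The ratio in part (a) is at most $896\beta/\delta\le56\beta K\le\Gamma_0$. ∎

## 4 Proof of the Teams theorem (Theorem 4)

We would like to cut the list of bidders where $G$ crosses prescribed values. The crossing point is unstable, because a small change in $G$ can move it to any of many positions. We replace it by a nearby dyadic point, whose depth is chosen so that only a few points compete.

Let $h=\log_2n$. For $r=1,\dots,6$, define the *target* $\tau_r=r\Gamma/7$. Fix one target $\tau$. The *margin* of a dyadic interval $U=(a,b]$ is
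$$\mu(U)=\min\{\tau-G(a),\ G(b)-\tau\}.$$

A *marker* is a pair $(U,c)$, where $U$ is a dyadic interval of depth $k\in\{0,\dots,h-1\}$, and $c$ is its left endpoint, midpoint or right endpoint. The *type* of the marker records the parity of $k$ and which of the three points $c$ is. Its *score* is
$$\min\bigl\{\mu(U)-20(k+1),\ \ 20(k+2)-|G(c)-\tau|\bigr\}.$$

**Lemma 11.** *Some marker has score at least $0$. The markers of score at least $-8$ have distinct types and satisfy $|G(c)-\tau|\le\Gamma/28$.*

*Proof.* Let $t$ be the bidder with $G(t-1)<\tau\le G(t)$, and consider the dyadic intervals that contain $t$. The whole list has margin at least $\Gamma/7\ge20$, while the singleton $\{t\}$ has margin at most $1$.

Let $U$ be the deepest of these intervals with $\mu(U)\ge20(k+1)$, where $k$ is its depth. Then $k<h$. The half of $U$ that contains $t$ has margin less than $20(k+2)$, so it has an endpoint $c$ with $|G(c)-\tau|<20(k+2)$. The marker $(U,c)$ has nonnegative score.

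Now let $(U,c)$ and $(U',c')$ have scores at least $-8$ and depths $k\le k'$. Both intervals have positive margin, so both contain $t$, and $U'\subseteq U$.

Suppose $k'\ge k+2$. Then $U'$ lies within one half of $U$, so $c$ is not strictly between the endpoints of $U'$. Monotonicity of $G$ gives
$$20(k+3)-8\le\mu(U')\le|G(c)-\tau|\le20(k+2)+8,$$
which is false. Thus the depths differ by at most one. If the types agree, then $k=k'$, $U=U'$ and $c=c'$.

Finally, $|G(c)-\tau|\le20(h+1)+8\le\Gamma/28$. ∎

*Proof of Theorem 4.* A team of class $r\in\{1,2,3\}$ is a pair of markers, $(U,c)$ for the target $\tau_{2r-1}$ and $(U',c')$ for the target $\tau_{2r}$. Its bidders are $(c,c']$, and its score is the smaller of the two marker scores. Its type consists of $r$ and the two marker types, which gives $3\cdot6\cdot6=108$ types.

Property 1 is immediate from the formula for the score. Property 2 and the distinctness of types follow from Lemma 11.

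Consecutive targets differ by $\Gamma/7$, and markers of score at least $-8$ lie within $\Gamma/28$ of their targets. Hence such markers are strictly ordered by target, and markers of consecutive targets have $G$-values at least $\Gamma/14$ apart. This proves the rest of property 3. ∎

## 5 Proof of the Votes theorem (Theorem 5)

We show that, for each spread certificate, a small set of votes meets all of its bad tests. The certificate then casts a vote that *covers* this set. Covering will have no short cycles, so some certificate in the collection covers none of the votes cast.

Set
$$r=\lceil32\,\delta^{-1}\ln(nmL)\rceil,\qquad d=2gr .$$
These numbers do not depend on the size of $\mathcal Y$, which we choose next.

### 5.1 Covering without short cycles

**Lemma 12.** *There is a set $\mathcal Y$ with $\ln|\mathcal Y|=O(d^g\log d)$ and a relation "covers" on it, with the following properties.*

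1. *Any set of at most $d$ elements is covered by a common element.*
2. *The relation has no directed cycle of length between $1$ and $g$.*

*Proof.* An element of $\mathcal Y$ is a sequence $(Y_0,\dots,Y_g)$ of subsets of $[d^{g+1}]$ such that $|Y_0|=1$, $|Y_j|\le d^j$, and $Y_0$ is disjoint from $Y_1\cup\dots\cup Y_g$. The bound on $|\mathcal Y|$ follows by counting. We say that $Y$ covers $Z$ if $Z_j\subseteq Y_{j+1}$ for all $0\le j<g$.

Given at most $d$ elements, let $Y_{j+1}$ be the union of their sets $Z_j$, for $0\le j<g$. These unions contain at most $d+\dots+d^g<d^{g+1}$ numbers in total. So we can choose $Y_0$ outside all of them, which proves property 1.

A cycle of length $j\le g$ through $Y$ would give $Y_0\subseteq Y_j$, which is impossible. ∎

Order $\mathcal Y$ arbitrarily, and set
$$K=\bigl\lceil16\,\delta^{-1}\ln\bigl(C(2|\mathcal Y|)^g\bigr)\bigr\rceil .$$
Then $K\ge16/\delta$ and $K=\log^{O(1)}(nm)$.

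### 5.2 The colorings

A *list* is a sequence of $K$ triples $(i,x,\lambda)$ with distinct bidders and distinct items. A list *fails* a test if the test matches fewer than $\delta K/2$ of its triples. Tests are *disjoint* if their sets of votes are pairwise disjoint.

**Lemma 13.** *The functions $\mathrm{col}_y$ and $\mathrm{lev}_y$ can be chosen so that no list fails $r$ disjoint tests.*

*Proof.* Choose all their values independently and uniformly at random. A test $(\Theta,\chi)$ matches each triple of a fixed list with probability $C^{-2|\Theta|}/L\ge\delta$, independently across the triples. By the Chernoff bound, the list fails the test with probability at most $e^{-\delta K/8}$. These events are independent for disjoint tests.

There are at most $(nmL)^K$ lists, and at most $C(2|\mathcal Y|)^g\le e^{\delta K/16}$ tests. So the probability that some list fails $r$ disjoint tests is at most
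$$(nmL)^K\,e^{r\delta K/16}\,e^{-r\delta K/8}\le(nmL)^{-K}<1.\qquad∎$$

We fix such functions once and for all.

**Lemma 14.** *For every $K$-spread certificate there is a set $B$ of at most $d$ votes such that every bad test contains a vote of $B$.*

*Proof.* Lay out the items as consecutive half-open intervals of lengths $q_x$ in $[0,q(M))$, keeping the items of each owner together. Choose $u$ uniformly in $[0,q(M)/K)$. Select the items that contain the points $u+jq(M)/K$, for $j=0,\dots,K-1$.

Each owner occupies length at most $q(M)/K$. Hence the selected items have distinct owners, and their triples form a list. Item $x$ is selected with probability $Kq_x/q(M)$.

A bad test therefore matches fewer than $\delta K/4$ triples of this random list in expectation. By Markov's inequality, the list fails that test with probability greater than $1/2$. If there were $2r$ disjoint bad tests, some list would fail more than $r$ of them, contradicting Lemma 13.

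So a maximal family of disjoint bad tests has fewer than $2r$ members. Let $B$ be the union of their sets of votes. Then $|B|\le2gr=d$, and by maximality $B$ meets every bad test. ∎

### 5.3 Existence of a good certificate

*Proof of Theorem 5.* A $K$-spread certificate casts the first vote that covers its set $B$ from Lemma 14. Such a vote exists by Lemma 12. Every other certificate casts a fixed vote.

Consider a collection of at most $g$ spread certificates. If each of their votes covered some vote of the collection, possibly itself, we would obtain a cycle of length at most $g$. Hence the vote of some certificate covers none of the votes cast.

That vote covers every element of the certificate's set $B$, so none of the votes cast lies in $B$. By Lemma 14, every test formed from these votes is good for this certificate. ∎
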